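\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\p}{\partial}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\qq}{\mathbf q}
\newcommand{\vv}{\mathbf v}
\newcommand{\ww}{\mathbf w}
\newcommand{\ff}{\mathbf f}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\sD}{\mathscr D}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eop}{\hfill$\square$\medskip}
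\newcommand{\step}[2]{\medskip\noindent{\bf Step #1. #2.}}

\begin{document}
\title{Well-posedness and Ill-posedness of Hydrodynamics on a Self-gravitating Thin Shell}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A fluid shell in general relativity is a moving hypersurface which separates two vacuum regions and is coupled to them by Israel's junction conditions. We study its Cauchy problem, without symmetry or smallness assumptions, for a barotropic fluid with subluminal sound speed. We prove that solvability is decided by the sign of the surface pressure. If the shell is under tension, all smooth compatible data have a smooth development, which is unique up to isometry. If the pressure is positive at one point, generic smooth compatible data have no smooth development near that point. Both proofs rest on the ellipticity of the equations of motion of the shell at those frequencies where the energy method loses a derivative.
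\end{abstract}

\section{Introduction}

Thin shells model matter concentrated near a hypersurface. Since the work of Israel \cite{Is}, they have been used to describe gravitational collapse, phase boundaries and compact objects. Let $n\ge3$, and let $(M_\pm,g_\pm)$ be Lorentzian manifolds of dimension $n+1$ with a common timelike boundary $W$. Let $\nu$ be the unit normal pointing from $M_-$ to $M_+$, and let $h_\pm$ and $K_\pm=\frac12L_\nu g_\pm$ be the fundamental forms of $W$. We write $[f]=f_+-f_-$ and $\av f=\frac12(f_++f_-)$. A fluid shell is a solution of
\begin{equation}\label{sys}
\left\{\begin{array}{ll}
G(g_\pm)+\Lambda_\pm g_\pm=0&\text{in }M_\pm,\\
{}[h]=0&\text{on }W,\\
{}[K_{ab}]-[\tr K]h_{ab}=-S_{ab}&\text{on }W,
\end{array}\right.
\qquad S_{ab}=(\rho+p)u_au_b+ph_{ab}.
\end{equation}
Here $G$ is the Einstein tensor, $\Lambda_\pm$ are constants, and $u$ is a future unit timelike vector field on $W$. The density $\rho$ takes values in an open interval $I$, on which the pressure $p=p(\rho)$ is smooth and satisfies
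\begin{equation}\label{eos}
\rho>0,\qquad \rho+p>0,\qquad 0<p'<1.
\end{equation}
We use $V=\rho u$ as the fluid unknown.

In spherical symmetry (\ref{sys}) reduces to an ordinary differential equation; see \cite{Is,BLP}, and \cite{Sm} for the formation of shells from dust. For nonspherical perturbations of static shells, growing modes were found by Bi\v c\'ak--Schmidt \cite{BiS} in Newtonian gravity, and by Yang--Bonga--Pan \cite{YBP} and Pitre--Schneider--Poisson \cite{PSP} in general relativity. In \cite{YBP} they are attributed to the positive pressure. These are linear results about symmetric solutions.

Nonlinear results without symmetry are known for related problems: the vacuum equations with a timelike boundary \cite{FN}, umbilic boundaries \cite{FS}, elastic bodies \cite{AOS}, and shells of null dust \cite{LR}. The work closest to ours is that of An--Anderson \cite{AA}. They solve the Dirichlet problem for the vacuum equations by the Nash--Moser method, provided the Brown--York tensor has Lorentzian signature. In (\ref{sys}) the boundary metric is unknown and is coupled to a fluid. We know of no earlier existence or nonexistence theorem for general smooth data in this problem.

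An \emph{initial data set} consists of two smooth solutions $(\Sigma_\pm,\bar g_\pm,k_\pm)$ of the vacuum constraint equations with constants $\Lambda_\pm$, and of an initial value $V_0=\rho_0u_0$. The manifolds $\Sigma_\pm$ have a common compact boundary $\Gamma$, on which they induce the same metric $\sigma$. The vector $V_0$ is a future timelike section of $\R e_0\oplus T\Gamma$, and $\rho_0\in I$. We put $\Sigma=\Sigma_+\cup\Sigma_-$.

A \emph{development} is a solution of (\ref{sys}) on neighborhoods $M_\pm$ of $\{0\}\times\Sigma_\pm$ in $[0,\infty)\times\Sigma_\pm$, smooth up to the boundary, which induces the data. We require the future unit normal $e_0$ of $\Sigma_\pm$ to be tangent to $W$ along $\Gamma$. This is only a choice of the initial slice. The data are \emph{compatible} if there are smooth $(g_\pm,V)$ with all these properties, except that the first and third equations of (\ref{sys}) need only hold to infinite order at $t=0$. These are the usual corner conditions, and they are clearly necessary. We prove the following two results.

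\begin{Theorem}\label{thm1}
Assume (\ref{eos}). Every compatible initial data set with $p(\rho_0)<0$ on $\Gamma$ has a development. Any two developments are isometric near $\Sigma$, by a map which is the identity on $\Sigma$ and preserves $W$ and $V$.
\end{Theorem}

The second result is local, so we state it on a collar.

\begin{Theorem}\label{thm2}
Assume (\ref{eos}). Fix compatible data on $\Sigma_-=\Gamma\times[-y_0,0]$ and $\Sigma_+=\Gamma\times[0,y_0]$, with $p(\rho_0(x_0))>0$ at some $x_0\in\Gamma$. Let $\sD$ be the set of all initial data which have the same $V_0$ and agree with the given data to infinite order along $\Gamma$, with the $C^\infty$ topology. All elements of $\sD$ are compatible. Those whose restriction to some neighborhood of $x_0$ has a development form a meager subset of $\sD$.
\end{Theorem}

\begin{Remark}
The space $\sD$ is completely metrizable, so the data without a development are dense in it. A static shell between a Minkowski interior and a Schwarzschild exterior of positive mass has $p>0$. Thus arbitrarily small smooth perturbations of its data on a collar have no smooth evolution at all. Theorem \ref{thm1} applies, for instance, to the Chaplygin gas $p=-A/\rho$ with $\rho^2>A>0$. We do not treat the borderline case $\max_\Gamma p(\rho_0)=0$, nor the limits $p\equiv0$ and $p\equiv-\rho$ of (\ref{eos}).
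\end{Remark}

The main obstacle is a loss of derivatives. Suppose that $g_\pm\in H^{s+1}$ in coordinates attached to the shell. The fluid equations contain $\p h$, so they give $V\in H^{s-1/2}(W)$. The junction condition is of Neumann type, with data depending on $V$. To return to $g_\pm\in H^{s+1}$, the energy method needs $V\in H^{s+1/2}(W)$.

We take the idea of recovering the surface from its curvature from Wang--Zhang--Zhang \cite{WZZ}, who, building on \cite{AM}, removed a similar loss for a fluid membrane. They give up the Lagrangian parametrization and regain the regularity of the surface from the elliptic relation $\Delta\mathbf R=2EH\mathbf n$ between position and curvature. This relation follows from their other equations, but they put it into the iteration as an independent equation and prove consistency at the end.

For a shell, the corresponding relation is
\begin{equation}\label{rel}
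S^{ab}\av{K_{ab}}+[\Lambda]=0 .
\end{equation}
In place of the isothermal coordinates of \cite{WZZ}, we use a harmonic gauge across the shell, in which the shell has a normal displacement $\phi$. Then (\ref{rel}) is an equation for $\phi$ with symbol $S^{ab}\zeta_a\zeta_b$. It is a two-sided version of an equation in \cite{AA}. Our main observation is that this equation and the fluid equations are \emph{elliptic at all causal covectors} of $W$, while at spacelike covectors the wave equation in the bulk is elliptic. This restores the missing derivative. If $p<0$, the equation for $\phi$ is hyperbolic and the iteration converges. If $p>0$, it is elliptic everywhere, and a short gravitational pulse striking the shell contradicts the resulting estimate.

Section 2 collects the geometric identities. In Section 3 we introduce an extended system, whose linearization is studied in Section 4. Theorem \ref{thm1} is proved in Section 5 and Theorem \ref{thm2} in Section 6. Standard estimates are recalled in the appendix.

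\section{The thin shell model}

\subsection{Variation of the geometric tensors}

We use coordinates $(x^a,y)=(t,x',y)$ with $W=\{y=0\}$ and $\pm y\ge0$ in $M_\pm$. Smooth always means smooth up to $W$ from each side. A metric is in \emph{normal form} if $[h]=0$ and $g=dy^2+h$ on both sides of $W$. The connection of $h$ is denoted by $D$.

The symbol $O(\cdot)$, applied to unknowns, denotes a linear expression in them. Its coefficients are smooth functions of the point and of the $2$-jet of the fields at which we linearize. On $W$ it may contain the traces from both sides.

Let $g$ be in normal form. Put $(\beta\ga)_\mu=\nabla^\alpha\ga_{\alpha\mu}-\frac12\p_\mu\tr\ga$ and $(\delta^*Z)_{\alpha\mu}=\frac12(\nabla_\alpha Z_\mu+\nabla_\mu Z_\alpha)$. Under a variation $\ga$ of $g$,
\begin{align}
\Ric'\ga&=-\tfrac12\Box\ga+\delta^*\beta\ga+O(\ga,\p\ga),\label{varRic}\\
K'_{ab}\ga&=\tfrac12(\p_y\ga_{ab}-\p_a\ga_{by}-\p_b\ga_{ay})+O(\ga).\label{varK}
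\end{align}
On $W$ we have
\begin{equation}\label{beta}
\begin{aligned}
(\beta\ga)_a&=\p_y\ga_{ay}+h^{bc}\p_b\ga_{ca}-\tfrac12\p_a(h^{bc}\ga_{bc}+\ga_{yy})+O(\ga),\\
(\beta\ga)_y&=\tfrac12\p_y\ga_{yy}-\tfrac12h^{ab}\p_y\ga_{ab}+h^{ab}\p_a\ga_{by}+O(\ga).
\end{aligned}
\end{equation}
For a vector field $\xi$, we have $\beta L_\xi g=\nabla^\alpha\nabla_\alpha\xi+\Ric(\xi)$ and, on $W$,
\begin{equation}\label{Lie}
(L_\xi g)_{ay}=h_{ab}\p_y\xi^b+\p_a\xi^y+O(\xi),\qquad (L_\xi g)_{yy}=2\p_y\xi^y+O(\xi).
\end{equation}
If $\xi=\phi\p_y$ on $W$, the variation $L_\xi g$ gives
\begin{equation}\label{varnormal}
h'_{ab}=2\phi K_{ab},\qquad K'_{ab}=-D_aD_b\phi+O(\phi).
\end{equation}

\subsection{The equations of motion of the shell}

The third equation of (\ref{sys}) is equivalent to
\[
[K_{ab}]=\kappa_{ab},\qquad \kappa_{ab}=-S_{ab}+\frac{\tr S}{n-1}h_{ab}.
\]
The Codazzi and Gauss equations read $G(\nu,\p_a)=D^bK_{ab}-D_a\tr K$ and $2G(\nu,\nu)=(\tr K)^2-K^{ab}K_{ab}-R_h$. Hence the two junction conditions imply
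\begin{equation}\label{GC}
[G+\Lambda g](\nu,\p_a)=-D^bS_{ab},\qquad [G+\Lambda g](\nu,\nu)=S^{ab}\av{K_{ab}}+[\Lambda].
\end{equation}
In particular, a solution of (\ref{sys}) satisfies the Euler equations $D^bS_{ab}=0$ and the relation (\ref{rel}).

Let $\Pi$ be the projection onto $u^\perp$ in $TW$. A variation $\omega$ of $V$ at fixed $h$ corresponds to $\dot\rho=-h(u,\omega)$ and $\dot u=\Pi\omega/\rho$. The principal part of the linearized Euler equations is
\[
\cE\omega=\big(u\cdot D\dot\rho+(\rho+p)D\cdot\dot u,\ \ (\rho+p)\Pi(u\cdot D\dot u)+p'\,\Pi D\dot\rho\big).
\]
It becomes symmetric when the first component is multiplied by $p'/(\rho+p)$. Its symbol is then definite if $(u\cdot\zeta)^2>p'|\Pi\zeta|^2$. By (\ref{eos}), this holds for every causal $\zeta\ne0$.

\begin{Lemma}\label{jets}
Consider two initial data sets which have the same $V_0$ and agree to infinite order along $\Gamma$.

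(a) If one of them is compatible, so is the other.

(b) Suppose that both have developments near $x_0\in\Gamma$. Extend each side smoothly, and identify the developments by Gaussian coordinates based on $\Sigma_\pm$. Then their metrics, their hypersurfaces $W$ and their fields $V$ agree to infinite order along $\Gamma$ near $x_0$.
\end{Lemma}

\pf (a) Keep the lapse and shift of the approximate solution $g^0$ of the first data set. The evolution equations determine all time derivatives of the spatial metric at $t=0$ from the data. For the second data set, they differ from those of $g^0$ by functions which are flat at $y=0$. Borel summation gives a metric $g$ with these derivatives and with $g-g^0$ flat on $W$. By the constraints and the Bianchi identity, $g$ solves the vacuum equations to infinite order at $t=0$.

(b) For the same reason, the Taylor series of $g_\pm$ at $\Gamma$ in Gaussian coordinates is determined by the data. In these coordinates $W$ is a graph $y=f_\pm(t,x')$, with $f_\pm=\p_tf_\pm=0$ at $t=0$. On it,
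\[
S^{ab}K^\pm_{ab}=-[\Lambda]\pm\tfrac12S^{ab}\kappa_{ab},\qquad D^bS_{ab}=0.
\]
At $t=0$ we have $S^{00}\ge\rho>0$, and $dt$ is noncharacteristic for $\cE$. So these equations can be solved for $\p_t^2f_\pm$ and then for $\p_tV$. They determine all time derivatives by induction. \eop

\section{The extended system}

\subsection{Reduction to a compact manifold}

Choose $y$ on $\Sigma_\pm$ so that $\p_y$ is the unit normal of $\Gamma$. Let $(g^0,V^0)$ be an approximate solution given by compatibility. We first arrange that $\p_t=e_0$ on $\Gamma$. We then apply a diffeomorphism of each side which is the identity on $W\cup\Sigma$ and makes $\p_y=\nu$ on $W$. Now $g^0$ is in normal form.

Let $M=\R\times\Gamma\times S^1$, cut along $W=\{y=0\}$. A \emph{background} is a triple $\qq=(g,Z,V)$ on $M$ such that:
\begin{itemize}
\item $g$ is in normal form, $\p_t$ is timelike, and the slices of constant $t$ are spacelike;
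\item $Z$ is a $1$-form with $[Z]=0$, and $V$ is future timelike on $W$ with $\rho\in I$;
\item $\qq$ is independent of $t$ for $|t|\ge1$.
\end{itemize}
The conditions on $g$ are convex. Cutting off to $(-dt^2+\sigma+dy^2,0,V_0)$, we obtain a background $\qq^0$ which equals $(g^0,0,V^0)$ for small $t\ge0$ and small $|y|$. If $p(\rho_0)<0$, we can keep $p<0$ on all of $W$.

\subsection{The new equations}

We solve $P(\qq)=0$, where $P=(P_1,\dots,P_4)$ is given by
\begin{equation}\label{ext}
\begin{aligned}
P_1&=\Ric(g)-\tfrac{2\Lambda}{n-1}g-\delta^*Z-R^0,& P_2&=[K_{ab}]-\kappa_{ab},\\
P_3&=D^bS_{ab},& P_4&=S^{ab}\av{K_{ab}}+[\Lambda].
\end{aligned}
\end{equation}
Here $\Lambda(y)$ and $R^0$ are fixed and smooth, with $\Lambda=\Lambda_\pm$ and $R^0=0$ near $W$. By (\ref{GC}), we can choose $R^0$ so that $P(\qq^0)$ is flat at $t=0$. When $[h]\ne0$, we define $P$ by using $\av h$ for $h$.

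The equations $P_3=P_4=0$ are consequences of (\ref{sys}), but we now treat them as independent. The unknown $Z$, as in the Z4 formalism \cite{Z4}, makes room for them.

\subsection{Linearization}

Let $\qq$ be a background. Our linear unknown is $Y=(\ga,\phi,\omega)$. Here $\ga$ is a symmetric tensor on $M$, while $\phi$ is a function and $\omega$ a vector field on $W$. We put $U=(\omega,\phi,d\phi)$ and impose
\begin{equation}\label{jump}
[\ga]=b\phi,\qquad b_{ab}=-2\kappa_{ab},\quad b_{\mu y}=0.
\end{equation}
Fix a cutoff $\chi(y)$, equal to $1$ near $0$ and supported where $\Lambda=\Lambda_\pm$ and $R^0=0$. On each side let $\xi=\chi(\phi\p_y+y\xi_1)$, where $\xi_1$ is independent of $y$ and is chosen so that $(\ga+L_\xi g)_{\mu y}=0$ on $W$. By (\ref{Lie}), $\xi_1=O(\ga,U)$. We associate with $Y$ the variation
\begin{equation}\label{qdot}
\dot\qq=(\dot g,\dot Z,\dot V)=(\ga+L_\xi g,\ \beta\ga+L_\xi Z,\ \omega).
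\end{equation}
From (\ref{varRic})--(\ref{varnormal}) and (\ref{jump}) we get $[\dot g_{ab}]=2\phi P_2$ and
\begin{equation}\label{lin}
\begin{aligned}
P_1'\dot\qq-L_\xi P_1&=-\tfrac12\Box\ga+O(\ga,\p\ga),\\
P_2'\dot\qq&=\tfrac12[\p_y\ga_{ab}]+O(\ga,U),\\
[\dot Z_a]&=[\p_y\ga_{ay}]+O(\ga,U),\\
[\dot Z_y]&=\tfrac12[\p_y\ga_{yy}]-\tfrac12h^{ab}[\p_y\ga_{ab}]+O(\ga,U),\\
P_3'\dot\qq&=\cE\omega+O(\ga,\p\ga,U),\\
P_4'\dot\qq&=-S^{ab}D_aD_b\phi+S^{ab}\av{\tfrac12\p_y\ga_{ab}-\p_a\ga_{by}}+O(\ga,U).
\end{aligned}
\end{equation}
In the second line the Hessians of $\phi$ cancel. In lines two to four, tangential derivatives fall only on $[\ga]=b\phi$ and on $\phi$.

Therefore, imposing (\ref{jump}) and prescribing the left-hand sides of (\ref{lin}) amounts to a system
\begin{equation}\label{L}
(\cA-\cB)Y=F=(F_1,\dots,F_5),
\end{equation}
where, for a smooth matrix $C$,
\begin{align*}
\cA Y&=\big(\Box\ga,\ [\ga]-b\phi,\ [\p_y\ga]-CU,\ \cE\omega,\ S^{ab}D_aD_b\phi\big),\\
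\cB Y&=\big(O(\ga,\p\ga),\ 0,\ O(\ga),\ O(\ga,\p\ga,U),\ O(\ga,\p\ga,U)\big).
\end{align*}
Here $F_2=0$, and the other components of $F$ are linear combinations of the prescribed quantities. Only times $t\le1/2$ matter, so we cut off $\cB$ to vanish for $t\ge1$.

We regard all sections as vector-valued functions. To do so, we add complementary bundles with the decoupled operators $\Box$ in $M$ and $u\cdot\p$ on $W$. From now on $\Box$ is the scalar wave operator acting on components.

\section{The linearized system}

For $\la\ge1$ we use the weighted norms
\[
\|f\|_s=\sum_{j+|\alpha|\le s}\la^j\|e^{-\la t}\p^\alpha f\|_{L^2(M)},\qquad
|f|_s=\|(\la^2-\p_t^2-\Delta_\sigma)^{s/2}(e^{-\la t}f)\|_{L^2(W)}.
\]
Note that $|f|_{s+1}\simeq|df|_s$, so $|\phi|_{1/2}\lesssim|U|_{-1/2}$. Implicit constants never depend on $\la$. Put
\begin{align*}
\cN_s(Y)&=\|\ga\|_{s+1}+|\p_y\ga_\pm|_{s-1/2}+|U|_{s-1/2},\\
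\cM_s(F)&=\|F_1\|_s+|F_2|_{s+3/2}+|F_3|_{s+1/2}+|(F_4,F_5)|_{s-1/2}.
\end{align*}
We consider two cases.
\begin{itemize}
\item[(T)] $p<0$ on $W$.
\item[(C)] $p>0$ on $W$, and $\phi$ is supported in a fixed compact set on which the Carleman estimate (\ref{Carl}) holds.
\end{itemize}
Let $X_T$ be the space of smooth $\vv=(\dot g,\dot Z,\dot V)$ on $\{t\le T\}$ which vanish for $t\le0$ and satisfy $[\dot g]=0$, $\dot g_{\mu y}=0$ and $[\dot Z]=0$ on $W$. The norms $\|\cdot\|_{C^s}$ are unweighted and are taken over $\{t\le T\}$.

\begin{Theorem}\label{linear}
(i) In the cases (T) and (C), let $s\ge0$ be an integer and let $\la$ be large, depending on $s$. Every solution of (\ref{L}) with $\cN_{s+1}(Y)<\infty$ satisfies
\begin{gather}
\cN_s(Y)\lesssim\cM_s(F),\label{est1}\\
\cN_0(Y)+\la^{1/2}|U|_{-1/2}\lesssim\la^{-1}\|F_1\|_0+\cM_0(0,F_2,\dots,F_5).\label{est2}
\end{gather}

(ii) Let $\qq^0$ satisfy (T). There are $r$ and $\delta>0$ with the following property. Let $T\le1/2$ and $\qq=\qq^0+\vv$, where $\vv\in X_T$ and $\|\vv\|_{C^r}\le\delta$. For every smooth $F$ on $\{t\le T\}$ vanishing for $t\le0$, the system (\ref{L}) has a unique smooth solution vanishing for $t\le0$. It satisfies
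\begin{equation}\label{tame}
\|Y\|_{C^s}\le C_s\big(\|F\|_{C^{s+r}}+\|\vv\|_{C^{s+r}}\|F\|_{C^0}\big),
\end{equation}
with $C_s$ independent of $T$ and $\vv$.
\end{Theorem}

\pf In (ii) we extend $\vv$ and $F$ to all times, with support in $0\le t\le1$, by Lemma \ref{smooth}. In (i) we take $\vv=0$. The constants in Steps 1--3 depend on only finitely many derivatives of the background. They are therefore uniform when $\|\vv\|_{C^{r_0}}$ is small, for some $r_0=r_0(n)$.

\step{1}{The equations on the shell}
Put $\phi_0=u\cdot D\phi$ and $\phi_1=\Pi D\phi$. Then
\begin{gather*}
u\cdot D\phi=\phi_0,\qquad \rho\,u\cdot D\phi_0+p\,D\cdot\phi_1=S^{ab}D_aD_b\phi+O(U),\\
\Pi(u\cdot D\phi_1)-\Pi D\phi_0=O(U).
\end{gather*}
The left-hand sides and $\cE$ together form a first order operator $\cL=A^a\p_a$ acting on $U$, with
\[
|\cL U|_{-1/2}\lesssim H+|U|_{-1/2},\qquad H=|\cE\omega|_{-1/2}+|S^{ab}D_aD_b\phi|_{-1/2}.
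\]
The block acting on $(\phi,\phi_0,\phi_1)$ has determinant $(u\cdot\zeta)^{n-1}\big(\rho(u\cdot\zeta)^2+p|\Pi\zeta|^2\big)$. Thus (\ref{eos}) gives
\begin{equation}\label{ell}
\det(A^a\zeta_a)\ne0\quad\text{if }\zeta\ne0\text{ and }h^{ab}\zeta_a\zeta_b\le0.
\end{equation}
In the case (T), this block becomes symmetric hyperbolic when its last equation is multiplied by $-p$, and we apply Lemma \ref{shell}(a). In the case (C), we apply Lemma \ref{shell}(a) to $\omega$ and (\ref{Carl}) to $\phi$. In both cases, for large $\la$,
\begin{equation}\label{E2}
\la^{1/2}|U|_{-1/2}\lesssim H.
\end{equation}

\step{2}{Lifting of the jumps}
Let $B=|\cL U|_{-1/2}+\la|U|_{-1/2}$. We construct $\tilde\ga$ such that
\begin{equation}\label{lift}
[\tilde\ga]=b\phi,\qquad[\p_y\tilde\ga]=CU,\qquad \la\|\tilde\ga\|_1+\|\Box\tilde\ga\|_0\lesssim B.
\end{equation}
The usual lifting would cost $|U|_{1/2}$, so this is where the derivative is regained. We use the calculus recalled in the appendix, with $\av\zeta=(\la^2+|\zeta|^2)^{1/2}$.

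Let $N$ be the size of the matrices $A^a$. Then $d=\av\zeta^{-N}\det(A^a\zeta_a)$ is a real scalar symbol of order zero. Apply to $\cL U$ the operator of order $-1$ whose symbol is $\av\zeta^{-N}$ times the adjugate of $A^a\zeta_a$. This gives $|\Op(d)U|_{1/2}\lesssim B$. The derivatives of $\phi$ are components of $U$, and $[\Op(d),\p_a]$ has order zero. Hence
\begin{equation}\label{gain}
|\Op(d)U|_{1/2}+|\Op(d)\phi|_{3/2}\lesssim B.
\end{equation}

Next define
\[
\mu^2=h^{ab}\zeta_a\zeta_b+R\big(\la^2+\av\zeta^2d^2\big).
\]
This function is homogeneous of degree two in $(\zeta,\la)$. By (\ref{ell}), its first term is positive at the points of the unit sphere where $\la=d=0$. By compactness, $\mu\simeq\av\zeta$ for a large constant $R$. Put $m_j=\mu^{-j}e^{-|y|\mu}$ for $j=0,1$, and
\[
\tilde\ga=\tfrac12\chi(y)\big(\operatorname{sgn}(y)\,b\Op(m_0)\phi-C\Op(m_1)U\big).
\]
This function has the required jumps. On either half line, $y^i\p_y^lm_j$ is a symbol of order $l-i-j-\frac12$ with values in $L^2(dy)$. Therefore
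\[
\|\tilde\ga\|_1+\|y\p^2\tilde\ga\|_0\lesssim|\phi|_{1/2}+|U|_{-1/2}\lesssim\la^{-1}B.
\]

In normal form, $\Box=\p_y^2+h^{ab}\p_a\p_b$ up to $y$ times second order terms and up to first order terms. We have just estimated these. The symbol of $h^{ab}\p_a\p_b$ is $-h^{ab}\zeta_a\zeta_b$, up to $\la$ times a symbol of order one. Moreover $\p_y^2m_j=\mu^2m_j$. Consequently
\[
(\p_y^2+h^{ab}\p_a\p_b)\Op(m_j)=\Op(R\av\zeta^2d\,m_j)\Op(d)+\la T_j,
\]
where $T_j$ has order $\frac12-j$ with values in $L^2(dy)$. The first factor on the right has order $\frac32-j$. Now (\ref{gain}) yields (\ref{lift}).

\step{3}{The basic estimate}
We subtract from $\ga$ the function $\tilde\ga$ and an $H^2$ lifting of the remaining jumps. Lemmas \ref{trace} and \ref{trans} and (\ref{lift}) then give
\begin{equation}\label{E1}
\|\ga\|_1+|\p_y\ga_\pm|_{-1/2}\lesssim|U|_{-1/2}+\la^{-1}\cM_0(\cA Y).
\end{equation}
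Together with (\ref{E2}), this implies
\begin{equation}\label{basic}
\la^{1/2}\cN_0(Y)\lesssim\cM_0(\cA Y).
\end{equation}
By the trace theorem, $\cM_0(\cB Y)\lesssim\cN_0(Y)$. Inserting $\cA Y=F+\cB Y$ into (\ref{E2}) and (\ref{E1}), and taking $\la$ large, we obtain (\ref{est2}).

\step{4}{Higher derivatives}
Let $a_j=1+\|\vv\|_{C^{j+r_0}}$. By interpolation, $a_ia_j\lesssim a_{i+j}$. We differentiate $Y$ up to $s$ times along $\p_t$, along $(1-\chi)\p_y$, and along a fixed spanning family of vector fields on $\Gamma$, and apply (\ref{basic}). These fields are tangent to $W$ and commute with $\p_y$ near $W$.

In each commutator, at least one of the derivatives falls on a coefficient. A term with $j+1$ derivatives on the coefficient is bounded in $\cM_0$ by $a_j\cN_{s-j}(Y)$. For example, the third component produces $\p^{j+1}C\,\p^{s-j-1}U$, whose norm $|\cdot|_{1/2}$ is at most a constant times $a_j|U|_{s-j-1/2}$. Near $W$, the remaining normal derivatives are recovered by expressing $\p_y^2\ga$ through $\Box\ga$. We arrive at
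\[
\la^{1/2}\cN_s(Y)\lesssim\cM_s(\cA Y)+\widetilde\cN_s(Y),\qquad \cM_s(\cB Y)\lesssim\widetilde\cN_s(Y),
\]
where $\widetilde\cN_s=\sum_{j\le s}a_j\cN_{s-j}$. Define $\widetilde\cM_s$ in the same way, and sum these inequalities with the weights $a_j$. For $\la\ge\la_s$, with $\la_s$ independent of $\vv$, we find
\begin{equation}\label{contr}
\widetilde\cN_s(Y)\le C_s\la^{-1/2}\widetilde\cM_s(\cA Y),\qquad\widetilde\cM_s(\cB Y)\le C_s\widetilde\cN_s(Y).
\end{equation}
This proves (\ref{est1}).

\step{5}{Existence and uniqueness}
In the case (T), the system $\cA Y=F$ is triangular. We first solve the hyperbolic equations for $\omega$ and $\phi$, and then find $\ga$ from Lemma \ref{trans}. If $F$ is supported in $0\le t\le1$, the derivatives of $Y$ of a given order grow at most exponentially. The rate depends only on the order and on $\qq^0$, since the coefficients are fixed for $t\ge1$. So (\ref{contr}) applies, after increasing $\la_s$.

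It follows that the series $Y=\sum_i(\cA^{-1}\cB)^i\cA^{-1}F$ converges in $\widetilde\cN_s$ at $\la=\la_s$, with $\widetilde\cN_s(Y)\lesssim\widetilde\cM_s(F)$. Its terms do not depend on $s$, so $Y$ is smooth. Sobolev embedding and interpolation give (\ref{tame}).

Finally, let $Y$ solve the homogeneous system for $t\le T$ and vanish for $t\le0$. Extend $Y$ with compact support. The resulting $F$ is supported in $t\ge T$, so (\ref{est1}) gives $\cN_0(Y)\lesssim\la^2e^{-\la T}$. Letting $\la\to\infty$, we get $Y=0$ for $t\le T$. \eop

\section{The nonlinear system under tension}

In Sections 5.1--5.3 we assume $p(\rho_0)<0$. For $\vv\in X_T$, let $P(\vv)$ denote $P(\qq^0+\vv)$ on $0\le t\le T$. It is flat at $t=0$, and we extend it by zero to $t<0$. All constants are independent of $T$.

\subsection{Nonlinear estimates}

The operator $P$ has order two. So for $\vv$ and $\ff$ small in $C^2$,
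\begin{equation}\label{P}
\begin{gathered}
\|P(\vv)\|_{C^s}\le C_s(1+\|\vv\|_{C^{s+2}}),\qquad \|P'(\vv)\ff\|_{C^0}\lesssim\|\ff\|_{C^2},\\
\|P(\vv+\ff)-P(\vv)-P'(\vv)\ff\|_{C^0}\lesssim\|\ff\|_{C^2}^2.
\end{gathered}
\end{equation}

\begin{Proposition}\label{newton}
After increasing $r$, the following holds. For every $\vv\in X_T$ with $\|\vv\|_{C^r}\le\delta$ there is $\ff\in X_T$ such that
\begin{gather*}
\|\ff\|_{C^s}\le C_s(1+\|\vv\|_{C^{s+r}})\quad(s\ge0),\qquad\|\ff\|_{C^2}\lesssim\|P(\vv)\|_{C^r},\\
\|P(\vv)+P'(\vv)\ff\|_{C^0}\lesssim\|P(\vv)\|_{C^r}^2.
\end{gather*}
\end{Proposition}

\pf By Theorem \ref{linear}(ii), we can choose $Y$ so that the variation (\ref{qdot}) satisfies
\[
P(\vv)+P'(\vv)\dot\qq=(L_\xi P_1,0,0,0),\qquad[\dot Z]=0.
\]
The only condition in the definition of $X_T$ which fails for $\dot\qq$ is $[\dot g_{ab}]=0$. We obtain $\ff$ by subtracting $2\chi\phi P_2$ from $\dot g_{ab}$ on the side $y>0$. The first two estimates follow from (\ref{tame}) and (\ref{P}). The errors $L_\xi P_1$ and $\phi P_2$ are bilinear in $Y$ and $P(\vv)$, which gives the third. \eop

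\subsection{Iteration scheme}

We use a Nash--Moser iteration with quadratic error \cite{Ha}, arranged as in \cite{SR}. Let $J_\theta$ be the smoothing operators of Lemma \ref{smooth}. Put
\[
\vv_0=0,\qquad\vv_{i+1}=\vv_i+J_{\theta_i}\ff_i,\qquad\theta_{i+1}=\theta_i^{3/2},
\]
where $\ff_i$ is given by Proposition \ref{newton} for $\vv_i$. We claim that, for large $\theta_0$ and then small $T$,
\begin{equation}\label{ind}
\|\vv_i\|_{C^r}\le\delta,\qquad\|P(\vv_i)\|_{C^0}\le\theta_i^{-1}.
\end{equation}
For $i=0$ this holds when $T$ is small, because $P(0)$ vanishes at $t=0$. Assume (\ref{ind}) up to the index $i$. For $j\le i$,
\[
1+\|\vv_{j+1}\|_{C^{s+r}}\le C_s\theta_j^r(1+\|\vv_j\|_{C^{s+r}}).
\]
Since $\prod_{j<i}\theta_j\le\theta_i^2$, we get for every $s$
\[
\|\ff_i\|_{C^s}+\|P(\vv_i)\|_{C^s}\le C_s^{i+1}\theta_i^{2r}\le C_s'\theta_i^{3r},
\]
with $C_s'$ independent of $i$ and of $\theta_0\ge2$. Interpolating with a large $s$ gives $\|P(\vv_i)\|_{C^r}\lesssim\theta_i^{-9/10}$. Hence $\|\ff_i\|_{C^2}\lesssim\theta_i^{-9/10}$. A second interpolation gives
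\begin{equation}\label{sum}
\|\ff_i\|_{C^s}\le C_s\theta_i^{-1/2}\quad\text{for every }s.
\end{equation}
By (\ref{P}) and Proposition \ref{newton}, with $s=3r+4$,
\[
\|P(\vv_{i+1})\|_{C^0}\lesssim\theta_i^{-9/5}+\|(1-J_{\theta_i})\ff_i\|_{C^2}\lesssim\theta_i^{-9/5}+\theta_i^{2-s+3r}\lesssim\theta_i^{-9/5}.
\]
For large $\theta_0$, this and (\ref{sum}) prove (\ref{ind}) for $i+1$. By (\ref{sum}), $\vv_i$ converges in every $C^s$ to some $\vv\in X_T$ with $P(\vv)=0$.

\subsection{Consistency with Israel's equations}

Let $(g,Z,V)=\qq^0+\vv$. Both junction conditions hold. Near $W$, the equation $P_1=0$ reads
\[
G+\Lambda g=\delta^*Z-\tfrac12(\operatorname{div}Z)g.
\]
The Bianchi identity gives $\Box Z=O(Z,\p Z)$. On $W$, the $(y,a)$ and $(y,y)$ components of the right-hand side are
\[
\tfrac12(\p_yZ_a+\p_aZ_y)+O(Z),\qquad\tfrac12(\p_yZ_y-h^{ab}\p_aZ_b)+O(Z).
\]
Their jumps vanish by (\ref{GC}) and $P_3=P_4=0$. Since $[Z]=0$, it follows that $[\p_yZ]=O(Z)$. Moreover $Z$ is flat at $t=0$. Lemma \ref{trans} shows that $Z=0$ near $\Gamma$.

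Thus $(g,V)$ solves (\ref{sys}) near $\Gamma$. It induces the given data, because $\vv$ is flat at $t=0$. Away from $\Gamma$, the theorem of Choquet-Bruhat \cite{CB} provides a vacuum development and identifies it with ours on the overlap. This proves the existence part of Theorem \ref{thm1}.

\subsection{Comparison of two developments}

Here $p(\rho_0(x_0))$ may have either sign. Let $(g,V)$ be a development near $x_0$, in normal form, with $g$ equal to the Minkowski metric at $x_0=0$. Write $x=(x',y)$, and for a large constant $L$ put
\begin{equation}\label{tau}
\tau=L^{-1}\big(1-e^{-L(t+|x|^2)}\big),\qquad\Omega_T=\{t\ge0,\ \tau\le T\}.
\end{equation}
The lenses $\Omega_T$ shrink to $x_0$ as $T\to0$. In the coordinates $(\tau,x)$ the metric is still in normal form. We extend $(g,0,V)$ from a small lens to a background on $\R\times\mathbb T^{n-1}\times S^1$ on which $p$ has constant sign.

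From now on Section 4 is used with $\tau$ as the time. Functions on $\Omega_T$ which vanish to high order at $t=0$ are extended by zero to $\{\tau\le T\}$. The letter $c$ denotes constants depending only on $n$.

\begin{Lemma}\label{compare}
Let $(g',V')$ be a second development near $x_0$, whose data have the same $V_0$ and agree with the first to infinite order along $\Gamma$. There is an embedding $\Phi$ of some $\Omega_{T_0}$, fixing $\Sigma$ and mapping $W$ to $W'$, such that $\ww=(\dot g,\dot V)=(\Phi^*g'-g,\Phi^*V'-V)$ has the following properties. We write $Q$ for expressions which are at least quadratic in $(\ww,\p\ww,\p^2\ww)$.

(a) We have $\beta\dot g=Q$, and $\dot g(e_0,\cdot)=0$ on $\Sigma$. The Taylor coefficients of $\ww$ of order $i$ at a point of $\Sigma$ are smooth functions of the $(i+c)$-jet of the second data there. They vanish if this jet is that of the first data.

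(b) There is $Y=(\ga,\phi,\omega)$, with $\ga-\dot g$, $\phi$ and $\omega$ flat at $t=0$, such that $(\cA-\cB)Y=Q$. For $T\le T_0$ and large $\la$,
\begin{equation}\label{recover}
\sup_{\Omega_T}e^{-\la\tau}|\ww|\lesssim\la^c\sum_{|\alpha|\le c}\sup_{\Omega_T}e^{-\la\tau}|\p^\alpha Y|,
\end{equation}
with a constant depending only on the first development.

(c) Let $m$ be large. Suppose that $g'$, $g'^{-1}$ and $V'$ are bounded in $C^m$ on a fixed coordinate neighborhood of $x_0$. Then $T_0$, and the norms of $\ww$ and $Y$ in $C^{m-c}(\Omega_{T_0})$, are controlled by these bounds.
\end{Lemma}

\pf Identify $W$ with $W'$ by the normal exponential maps of $\Gamma$ in $(W,h)$ and $(W',h')$. On each side let $\Phi$ be the wave map from $g$ to $g'$ with these boundary values, and with $\Phi=\mathrm{id}$ and $d\Phi(e_0)=e_0'$ on $\Sigma$. This is a Dirichlet problem for a semilinear wave system. Its corner conditions hold to all orders by Lemma \ref{jets}(b). So it has a smooth solution on a small lens, controlled as in (c) by the usual energy estimates \cite{BS}.

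The wave map equation says that the difference of the connections of $\Phi^*g'$ and $g$ has zero $g$-trace. This gives $\beta\dot g=Q$. In Gaussian coordinates the data determine the Taylor series of $g'$, and the equation then determines that of $\Phi$. With Lemma \ref{jets}(b) for $V$, this proves (a).

Let $\xi$ be the solution, flat at $t=0$, of
\[
\beta L_\xi g=0,\qquad[\xi]=0,\qquad[(L_\xi g)_{\mu y}]=[\dot g_{\mu y}].
\]
By (\ref{Lie}), this problem is covered by Lemma \ref{trans}. Write $\xi=\xi^\top+\phi\p_y$ on $W$, and put
\[
\ga=\dot g-L_\xi g,\qquad\omega=\dot V-L_{\xi^\top}V.
\]
Then (\ref{jump}) holds and $\beta\ga=Q$. Both developments solve $P=0$ with $Z=0$, so $P'(\dot g,0,\dot V)=Q$. Also, $P'$ annihilates the Lie derivatives of the first solution along vector fields tangent to $W$. Hence every left-hand side of (\ref{lin}) is of the form $Q$, that is, $(\cA-\cB)Y=Q$.

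It remains to estimate $\xi$ by $Y$. Use geodesic coordinates on $W$, so that $h=-ds^2+\sigma_s$. By the choice of the boundary values, $\dot g(\p_s,\cdot)=0$ on $TW$. This means
\[
\p_s\xi^s=O(\ga,\phi),\qquad(\sigma_s)_{ij}\p_s\xi^j=\p_i\xi^s+O(\ga,\phi).
\]
Integration from $s=0$ bounds $\xi|_W$ in terms of $Y$. The weighted energy estimates for the Dirichlet problem for $\beta L_\xi g=0$, together with Sobolev embedding, then bound $\xi$ in $\Omega_T$. This proves (\ref{recover}). Each step costs a number of derivatives depending only on $n$, which gives (c). \eop

We can now finish the proof of Theorem \ref{thm1}. If the two data sets coincide, then $\ww$ and $Y$ are flat at $t=0$. We use (\ref{recover}) with a fixed $\la$, then Theorem \ref{linear}(ii), and then interpolation. For some fixed $s$ this gives
\[
\|\ww\|_{C^0(\Omega_T)}\lesssim\|\ww\|_{C^s(\Omega_T)}^2\lesssim\|\ww\|_{C^0(\Omega_T)}\|\ww\|_{C^{2s}(\Omega_T)},
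\]
uniformly in $T$. The last factor tends to zero with $T$, so $\ww=0$ near $x_0$. Near points of $\Sigma\setminus\Gamma$ we use \cite{CB}. The local isometries fit together, since each is determined by its $1$-jet along $\Sigma$. \eop

\section{Nonexistence under positive pressure}

We send a pulse of size $\ell$ towards the shell from a distance comparable to $\ell$. We shall show that the solutions cannot stay bounded in $C^m$ as $\ell\to0$, even when the amplitude of the pulse is an arbitrarily high power of $\ell$.

\subsection{A pulse in Minkowski space}

\begin{Lemma}\label{flat}
Let $S^{ab}$ be a constant fluid tensor with $\rho,p>0$ on the hyperplane $y=0$ of Minkowski space. There are a real, symmetric, trace-free and divergence-free tensor $k^*\in C_c^\infty(\R^n\cap\{y>1\})$ and a function $\Psi(t,x')$ with the following properties. The function $e^t\Psi$ is Schwartz, $S^{ab}\p_a\p_b\Psi=0$ for $t>-1$, and
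\begin{equation}\label{nonzero}
\int_{t>0,\,y=0}S^{ab}\big(\tfrac12\p_y\ga^*_{ab}-\p_a\ga^*_{by}\big)\Psi\ne0.
\end{equation}
Here $\ga^*$ is the solution of the flat wave equation with $\ga^*_{0\mu}=0$ and Cauchy data $(0,2k^*)$.
\end{Lemma}

\pf The form $S^{ab}$ is positive definite. So for $\zeta\in\R^{n-1}\setminus\{0\}$ there is a unique $z(\zeta)$ with $\operatorname{Re}z>0$ such that $\eta'=(z,i\zeta)$ satisfies $S^{ab}\eta'_a\eta'_b=0$. It is smooth and homogeneous of degree one. Fix $\zeta$ with $\operatorname{Re}z>1$. Let $\mu=(z^2+|\zeta|^2)^{1/2}$ with $\operatorname{Re}\mu>0$. Then $\eta=(z,i\zeta,\mu)$ is a complex null covector.

For $y<1$, solving the transformed wave equation gives
\[
\int_{t>0}e^{-zt-i\zeta\cdot x'}\ga^*\,dt\,dx'=\mu^{-1}e^{\mu y}B,\qquad B=\int e^{-i\zeta\cdot x'-\mu y}k^*\,dx.
\]
Hence the transform of the expression multiplying $\Psi$ in (\ref{nonzero}) is $\mu^{-1}T^{\alpha\beta}B_{\alpha\beta}$, where $S^{\alpha y}=0$ and
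\[
2T^{\alpha\beta}=\mu S^{\alpha\beta}-S^{\alpha a}\eta_a\delta^\beta_y-S^{\beta a}\eta_a\delta_y^\alpha .
\]
We have $T^{\alpha\beta}\eta_\beta=0$. So $T$ is a bilinear form on the space $E=\eta^\perp/\mathbb C\eta$, which has dimension $n-1$ and a nondegenerate metric.

Since $\mu\ne0$, the space $E$ is represented by the covectors $e\perp\eta$ with $e_y=0$. On these, $2T=\mu((\rho+p)u\otimes u+ph^{-1})$. As $n-1\ge2$, this is a multiple of the metric only if $u\cdot e=0$ for all such $e$. In that case $\eta'$ would be a nonzero multiple of $u_a$, which is impossible because $S^{ab}u_au_b=\rho\neq0$. Thus $T$ has a nonzero trace-free part on $E$.

Since $z\ne0$, the space $E$ is also represented by the spatial covectors orthogonal to $\eta$. So there is a spatial trace-free tensor $B_0$, transverse to $\eta$, with $T\cdot B_0\ne0$. Let $\pi_{ij}=\delta_{ij}\Delta-\p_i\p_j$ and
\[
k^*_{ij}=\Big(\pi_{il}\pi_{jq}-\frac1{n-1}\pi_{ij}\pi_{lq}\Big)\big(f\,(B_0)_{lq}\big),
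\]
where $f\in C_c^\infty(\{y>1\})$ and $\int e^{-i\zeta\cdot x'-\mu y}f=1$. This tensor is trace-free and divergence-free, and $B=z^4B_0$. Replacing $k^*$ by its real or imaginary part, we keep $T\cdot B\ne0$.

Finally, let $\Psi=\int e^{-z(\tilde\zeta)t-i\tilde\zeta\cdot x'}a(\tilde\zeta)\,d\tilde\zeta$ for $t>-1$, cut off to zero for $t<-2$. Here $a\ge0$ is a bump function concentrated near $\zeta$. Then (\ref{nonzero}) holds by continuity. \eop

\subsection{Solving the constraint equations}

We solve the constraints as an evolution problem in $y$, in the spirit of R\'acz \cite{Ra}. We use coordinates in which $x_0=0$ and $\bar g(0)$ is Euclidean.

\begin{Lemma}\label{constraint}
Let $(\bar g,k)\in\sD$, let $k^*$ be as above, and let $\ve=\ell^M$ with $M>4n$. For small $\ell$ there are data $(\bar g+\delta\bar g,k+\delta k)\in\sD$, equal to $(\bar g,k)$ for $y\le\ell$, such that
\begin{gather}
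\|(\delta\bar g,\delta k)\|_{C^i}\lesssim\ve\ell^{-i-n}\qquad(i\le M/2),\label{d1}\\
\sup_y\big\|\big(\delta\bar g,\ \p\delta\bar g,\ \delta k-\ve k^*(\cdot/\ell)\big)\big\|_{L^2(\Gamma)}\lesssim\ve\ell^{(n+1)/2}.\label{d2}
\end{gather}
\end{Lemma}

\pf On $\Sigma_+$ write $\bar g=\alpha^2+\sigma_y$, where $\alpha=dy/|dy|$, and put $\varpi=k-(\tr k)\bar g$. We look for
\[
\bar g'=\alpha'^2+e^{2\psi}\sigma_y,\qquad
\varpi'=\varpi+\ve k^*(x/\ell)+a\bar g'+\alpha'\otimes X+X\otimes\alpha',
\]
where $\alpha'=e^{-(n-1)\psi}\alpha$. The unknowns are two functions $\psi,a$ and a $1$-form $X$ tangent to the leaves. Let $e$ be the unit normal of the leaves for $\bar g'$, and let primes denote operators on the leaves. The Hamiltonian and momentum constraints take the form
\[
(n-1)\,e(e\psi)-\Delta'\psi=\dots,\qquad e(a)+\operatorname{div}'X=\dots,\qquad\nabla_eX+d'a=\dots,
\]
where the right-hand sides are smooth functions of $(x,\psi,\p\psi,a,X)$. This is a quasilinear symmetric hyperbolic system for $(\psi,\p\psi,a,X)$, with $y$ as the time. We solve it with zero data at $y=0$.

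The source is the value of the constraints at $\psi=a=X=0$. It is supported in $\{y\ge\ell,\ |x|\lesssim\ell\}$. Since $k^*$ is divergence-free for the metric $\bar g(0)$, the derivatives of order $i$ of the source are $O(\ve\ell^{-i})$. By the energy estimates for small solutions, a smooth solution exists up to $y=y_0$, vanishes for $y\le\ell$, and satisfies (\ref{d1}). The norm of the source in $L^1_yL^2(\Gamma)$ is $O(\ve\ell^{(n+1)/2})$. The $L^2$ estimate and the fact that $k^*$ is trace-free give (\ref{d2}). \eop

\subsection{Proof of Theorem \ref{thm2}}

The elements of $\sD$ are compatible by Lemma \ref{jets}(a). The rest of the proof has four steps.

\step{1}{Reduction to uniform bounds}
Fix a large integer $m$, depending only on $n$. Let $\sD_j$ be the set of data in $\sD$ which have a development on $\{0\le t\le1/j,\ |x|\le1/j\}$ with $g$, $g^{-1}$ and $V$ bounded by $j$ in $C^m$. It suffices to prove that each $\sD_j$ is nowhere dense.

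Suppose that the closure of $\sD_j$ contains a nonempty open set $\mathscr O$. Choose data in $\mathscr O\cap\sD_j$, with development $(g,V)$, and use the notation of Section 5.4. We take $L$ in (\ref{tau}) so large that Lemma \ref{shell}(b) applies. We are then in the case (C).

Apply Lemma \ref{flat} to $S(x_0)$, and then Lemma \ref{constraint}. Choose $M\ge4m$ so large that the perturbed data belong to $\mathscr O$ for all small $\ell$. These data are limits of elements of $\sD_j$. We apply Lemma \ref{compare} to the developments of those elements and pass to the limit by the Arzel\`a--Ascoli theorem.

For each $\ell$ we obtain $\ww$ and $Y$ on a fixed lens $\Omega_{T_0}$. They are bounded in $C^{m-c}$, and they satisfy (a) and (b) of Lemma \ref{compare} for the perturbed data, up to the order $m-c$. The estimates below involve a number of derivatives depending only on $n$, so this regularity is enough. Implicit constants are independent of $\ell$.

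\step{2}{Localization}
Let $\la=1/\ell$ and $\mathcal W=\sup_{\Omega_{T_0}}e^{-\la\tau}|\ww|$. By (\ref{d1}), the Taylor coefficients of $\ww$ of order $i$ at $t=0$ are $O(\ve\ell^{-i-c})$, and they vanish for $y<\ell$. Taylor's formula gives
\[
\|\ww\|_{C^{m/4}(\Omega_{4\sqrt\ell})}\lesssim\ell^{m/4}.
\]
On a cube of side $\ell$ the weight is comparable to a constant, and interpolation gives $|\p^i\ww|^2\lesssim\ell^{-2i}\|\ww\|_{C^0}\|\ww\|_{C^{2i}}$ there. Therefore
\begin{equation}\label{Q}
\sup_{\Omega_{3\sqrt\ell}}e^{-\la\tau}|\p^iQ|\lesssim\ell^{m/4-2i-4}\,\mathcal W\qquad(2i+4\le m/4).
\end{equation}

Let $\vartheta(t,y)$ be a cutoff which equals $1$ if $y\le1/2$ or $t\ge1/8$, and equals $0$ if $y\ge3/4$ and $t\le1/16$. Let $\chi_1$ equal $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Put
\[
\vartheta_\ell=\vartheta(t/\ell,y/\ell),\qquad Y'=\chi_1(\tau/\sqrt\ell)\,\vartheta_\ell Y.
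\]
Then $Y'$ vanishes to high order at $t=0$, and $\vartheta_\ell=1$ near $W$. We have
\begin{equation}\label{loc}
(\cA-\cB)Y'=\chi_1\vartheta_\ell Q+(F^\ell,0,0,0,0)+F^\infty,\qquad
F^\ell=\chi_1\big([\Box,\vartheta_\ell]\ga+O(\p\vartheta_\ell\,\ga)\big).
\end{equation}
The term $F^\infty$ contains the derivatives of $\chi_1$. It is supported where $e^{-\la\tau}\le e^{-1/\sqrt\ell}$, so its weighted norms are smaller than every power of $\ell$.

The set where $\vartheta_\ell\ne1$ lies in the wedge $\{y\ge2t\}$. Let $\Omega'$ be the part of this wedge in $\Omega_{3\sqrt\ell}$. Its future boundary is spacelike. So in $\Omega'$ the equation $\Box\ga=O(\ga,\p\ga)+Q$ can be estimated from the Cauchy data alone.

\step{3}{The quadratic terms are negligible}
By the higher order energy estimates in $\Omega'$ and (\ref{Q}), a weighted norm of $\ga$ of order $c$ in $\Omega'$ is bounded by $\ell^{-c}(\ve+\ell^{m/4}\mathcal W)$. The same bound follows for $F^\ell$, and then for $Y'$ by (\ref{loc}) and (\ref{est1}). Together these control $Y$ on $\Omega_{\sqrt\ell}$. By (\ref{recover}),
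\[
\mathcal W\lesssim\ell^{-c}\big(\ve+\ell^{m/4}\mathcal W\big).
\]
The number $c$ does not depend on $m$ or $M$. For large $m$ we conclude that $\mathcal W\lesssim\ve\ell^{-c}$. By (\ref{Q}),
\begin{equation}\label{neg}
\|e^{-\la\tau}Q\|_{L^2(\Omega')}+\cM_0(\chi_1\vartheta_\ell Q+F^\infty)\lesssim\ve\ell^{n+2}.
\end{equation}

\step{4}{Passage to the limit}
By (\ref{d2}), $\|\delta\bar g(\cdot,y)\|_{L^2(\Gamma)}\lesssim y\,\ve\ell^{(n+1)/2}$. On $\Sigma$ we have $e^{-\la\tau}\le e^{-y^2/(2\ell)}$ near $x_0$. The components $\p_t\dot g_{0\mu}$ are determined by $\beta\dot g=Q$, and $k^*$ is trace-free. It follows that, at $t=0$,
\begin{equation}\label{cauchy}
\big\|e^{-\la\tau}\big(\la\ga,\ \p_x\ga,\ \p_t\ga-2\ve k^*(\cdot/\ell)\big)\big\|_{L^2}\lesssim\ve\ell^{n/2+1/4}.
\end{equation}
The pulse $\ve k^*(\cdot/\ell)$ has $L^2$ norm of order $\ve\ell^{n/2}$. So the energy estimate bounds the norm $\|\ga\|_1$ over $\Omega'$ by a constant times $\ve\ell^{(n+1)/2}$. Hence $\la^{-1}\|F^\ell\|_0\lesssim\ve\ell^{(n+1)/2}$. Now (\ref{est2}) and (\ref{neg}) give
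\[
\cN_0(Y')+\la^{1/2}|U'|_{-1/2}\lesssim\ve\ell^{(n+1)/2}.
\]

We rescale the coordinates $(\tau,x)$ and set
\[
\ga_\ell=(\ve\ell)^{-1}\ga'(\ell\,\cdot),\qquad\phi_\ell=(\ve\ell^2)^{-1}\phi'(\ell\,\cdot),\qquad U_\ell=\ve^{-1}U'(\ell\,\cdot).
\]
These functions are supported in $\tau\ge0$. In the norms with $\la=1$,
\begin{equation}\label{scaled}
\|\ga_\ell\|_1+|\p_y\ga_{\ell,\pm}|_{-1/2}\lesssim1,\qquad|U_\ell|_{-1/2}+\ell|\phi_\ell|_{1/2}\lesssim\ell^{1/2}.
\end{equation}
The rescaled metrics converge locally to the Minkowski metric, with wave operator $\Box_0$. The rescaled functions $t$ and $\tau$ have the same limit. By (\ref{neg}) and (\ref{cauchy}), the rescaled $\ga$ converges to $\ga^*$ in the wedge. By the jump conditions in (\ref{loc}) and by (\ref{scaled}),
\[
|[\ga_\ell]|_{1/2}+|[\p_y\ga_\ell]|_{-1/2}\to0.
\]
So every weak limit $\ga_\infty$ of $\ga_\ell$ solves $\Box_0\ga_\infty=[\Box_0,\vartheta]\ga^*$ on all of $\R^{1+n}$ and vanishes for $t<0$. Thus $\ga_\infty=\vartheta\ga^*$ for $t\ge0$. The traces of $\p\ga_\ell$ from both sides converge weakly to those of $\p\ga_\infty$ in the weighted space $H^{-1/2}$. For the normal derivative this follows from Green's formula.

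The last line of (\ref{lin}) now reads
\[
S^{ab}(\ell\,\cdot)\p_a\p_b\phi_\ell=S^{ab}(\ell\,\cdot)\av{\tfrac12\p_y\ga_{\ell,ab}-\p_a\ga_{\ell,by}}+O(\ell\ga_\ell,U_\ell)+o(1),
\]
where $o(1)$ is measured in $|\cdot|_{-1/2}$. We integrate this equation against $\Psi$. The right-hand side tends to the nonzero number (\ref{nonzero}). Since $S^{ab}(0)\p_a\p_b\Psi=0$ on the support of $\phi_\ell$, the left-hand side equals
\[
\int\phi_\ell\,\p_a\p_b\big((S^{ab}(\ell\,\cdot)-S^{ab}(0))\Psi\big).
\]
As $e^\tau\Psi$ is Schwartz, this is bounded by a constant times $\ell|\phi_\ell|_0\lesssim\ell^{1/2}$. This contradiction proves Theorem \ref{thm2}. \eop

\begin{Remark}
The use of high frequency data to contradict an estimate forced by solvability goes back to Hadamard and Lax \cite{La}; see \cite{Me} for nonlinear systems. Here the Carleman estimate is what allows the amplitude $\ell^M$ to be small independently of the assumed regularity $m$.
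\end{Remark}

\section{Appendix}

\subsection{Traces and the transmission problem}

\begin{Lemma}\label{trace}
We have $|f_\pm|_{1/2}\lesssim\|f\|_1$ and $|\p_yf_\pm|_{-1/2}\lesssim\|f\|_1+\la^{-1}\|\Box f\|_0$. For given $f_2,f_3$ there is $f$ with $[f]=f_2$, $[\p_yf]=f_3$ and $\|f\|_2\lesssim|f_2|_{3/2}+|f_3|_{1/2}$.
\end{Lemma}

The first and third statements are the trace theorem with a parameter. The second follows from Green's formula, applied to an $H^1$ extension of a test function.

\begin{Lemma}\label{trans}
If $[f]=[\p_yf]=0$ and $\|f\|_2<\infty$, then $\la\|f\|_1\lesssim\|\Box f\|_0$ for large $\la$. The problem
\[
\Box f=O(f,\p f)+f_1,\qquad[f]=f_2,\qquad[\p_yf]=O(f)+f_3,
\]
with smooth data vanishing in the past, has a unique smooth solution vanishing in the past. It has the usual domain of dependence property.
\end{Lemma}

\pf Multiply by $e^{-2\la t}\p_tf$. The flux through $W$ is $[\p_yf\,\p_tf]=0$, so the usual global and local energy inequalities hold. For the general problem, subtract a smooth lifting of the data. A jump condition $[\p_yf]=Af$ is then removed by the substitution $f=(1+\frac12|y|\chi A)\tilde f$, with $\chi$ of small support. What remains is a wave system with Lipschitz principal coefficients on a closed manifold. It is solved by Galerkin's method \cite[Chapter 3]{LM}. The coefficients are smooth in $t$ and along $W$, so the solution can be differentiated in these directions. The equation then gives the normal derivatives on each side. \eop

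\subsection{Estimates on the shell}

A symbol of order $s$ satisfies $|\p_x^\alpha\p_\zeta^\beta a|\lesssim\av\zeta^{s-|\beta|}$, uniformly in $\la$. We put $\Op(a)=e^{\la t}a(x,-i\p,\la)e^{-\la t}$, using a quantization with $\Op(1)=1$. Then $|\Op(a)f|_{s'}\lesssim|f|_{s+s'}$, and $\Op(a)\Op(a')-\Op(aa')$ has order one less than $aa'$. The constants involve finitely many derivatives of the symbols. The same holds for symbols with values in a Hilbert space. This is the semiclassical calculus with parameter $1/\la$; see \cite{Zw,BS}.

\begin{Lemma}\label{shell}
(a) If $\cL$ is symmetrizable hyperbolic with respect to $t$, then $\la|U|_{-1/2}\lesssim|\cL U|_{-1/2}$ for large $\la$.

(b) Let $S^{ab}$ be positive definite near $x_0$, and take the function $\tau$ of (\ref{tau}) as the time, with $L$ large. For $\phi$ supported in a small neighborhood of $x_0$ and for large $\la$,
\begin{equation}\label{Carl}
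\la^{1/2}|\phi|_{1/2}\lesssim|S^{ab}D_aD_b\phi|_{-1/2}.
\end{equation}
\end{Lemma}

\pf With all indices raised by $1/2$, (a) is the energy inequality. With the same shift, (b) is the Carleman inequality for a real elliptic operator of second order \cite[Chapter VIII]{Ho}. That inequality holds for weights $\exp(\la e^{L\psi}/L)$ with $d\psi\ne0$ and $L$ large, and here $\psi=-t-|x'|^2$. Apply these inequalities to $\Op(\av\zeta^{-1/2})U$ and to $\Op(\av\zeta^{-1/2})\phi$, the latter multiplied by a cutoff equal to $1$ near the support of $\phi$. The commutators are bounded by $|U|_{-1/2}$ and $|\phi|_{1/2}$, respectively, and are absorbed for large $\la$. \eop

\subsection{Smoothing operators}

\begin{Lemma}\label{smooth}
The interpolation inequalities for the $C^s$ norms hold on $\{t\le T\}$ uniformly in $T\le1/2$. There is an extension operator to all times, with values supported in $t\le1$, which is uniformly bounded in each $C^s$ and preserves the conditions defining $X_T$. There are operators $J_\theta:X_T\to X_T$, $\theta\ge1$, such that for integers $0\le i\le j$,
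\[
\|J_\theta\ff\|_{C^j}\lesssim\theta^{j-i}\|\ff\|_{C^i},\qquad\|\ff-J_\theta\ff\|_{C^i}\lesssim\theta^{i-j}\|\ff\|_{C^j},
\]
uniformly in $T$.
\end{Lemma}

\pf The domains $\{t\le T\}$ are translates of each other, and we use Seeley's extension in $t$. In space we take the usual smoothing operators on a compact manifold with boundary. In time we convolve with $\theta\varrho(\theta t)$, where $\varrho$ is a Schwartz function supported in $[0,\infty)$, with integral one and vanishing higher moments. This uses only past values and preserves the vanishing for $t\le0$. Finally we restore the conditions on $W$ by subtracting $\chi(y)$ times the offending traces. This last operation is a projection onto $X_T$ which is bounded in every $C^s$, so the estimates persist. \eop

\end{document}
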